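\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\floors}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceils}[1]{\left\lceil #1 \right\rceil}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}

\title{Selection from read-only memory\\ for every rank and every workspace size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider deterministic comparison-based algorithms that find the $k$-th smallest of $N$ elements in a read-only array using $O(S)$ bits of workspace. Elmasry, Juhl, Katajainen, and Satti achieved $O(N\lg^*(N/S)+N\lg N/\lg S)$ time, provided that $S\ge\lg^3N$. We remove the restriction on $S$ and make the bound sensitive to the rank. For all $k\ge2$ and $\lg N\le S\le N$, our running time is
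\[
O\!\left(N\ceils{\frac{\lg k}{\lg(2S/\lg k)}}+N\lg^*\frac NS\right),
\]
and the second term disappears if $k\le N/\lg^2N$ or $S\le N^{1/\lg^*N}$. In particular, selection takes $O(N\lg k)$ time with a constant number of words, and the median takes $O(N\lg N/\lg\lg N)$ time with $\lg^{1+\varepsilon}N$ bits. A lower bound shows that, whenever the second term disappears and $S\ge\lg^{1+\varepsilon}k$, the time complexity is $\Theta(N\ceils{\lg k/\lg S})$. The main tool is a sampling procedure that finds an approximate median of the elements between two filters in linear time with a constant number of words.
\end{abstract}

\section{Introduction}

An instance of the selection problem consists of an array $x_1,\ldots,x_N$ of comparable elements and a rank $k$. The answer is the position of the $k$-th smallest element. Ties are broken by position. By symmetry, and since one scan finds the minimum, we assume throughout that $2\le k\le\ceils{N/2}$.

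With unrestricted memory, linear time suffices~\cite{BFPRT}. We work in the \emph{space-restricted random-access model}: the array is read-only, its elements can only be compared, and there are $O(S)$ writable bits, where $S\ge\lg N$. Words have $\Theta(\lg N)$ bits, and arithmetic and shifts take constant time, so short fields can be packed into words. Our algorithms are deterministic and our time bounds hold in the worst case.

We begin with an informal account of the algorithm for $O(1)$ words. As usual, two \emph{filters} enclose the answer, and the elements between them are \emph{active}. To reach $O(N\lg N)$ time it is enough to find, in $O(N)$ time, an approximate median of the active elements. These may be few and irregularly placed, and we cannot record where they are.

We represent them by a short list of \emph{zones}, which are intervals of the array. The distributions of the active elements in these zones, when averaged, should be close to the distribution of all active elements. We repeatedly split the zones and keep a few of the parts. As the zones shrink, scanning them becomes cheaper, and we can afford to split them more finely. Eventually they are small enough for brute force.

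The difficulty is to recognize a good choice of parts without knowing the quantiles that it must preserve. For this purpose we write the active elements of the parts as the columns of a matrix, stretched to a common height. A choice of columns that is representative within a typical row is representative overall. Moreover, its mean square error within the rows is a sum of terms that involve only three columns each. Three cursors and a few counters therefore suffice to evaluate a choice, and a greedy rule finds a good one.

\begin{table}[t]
\caption{Deterministic selection in the space-restricted random-access model. Here $\varepsilon>0$ is any constant. The last row holds if $k\le N/\lg^2N$ or $S\le N^{1/\lg^*N}$.}
\label{tab}
\begin{center}\small
\begin{tabular}{|l|c|c|}
\hline
\textbf{Source}&\textbf{Workspace in bits}&\textbf{Running time}\\
\hline
Munro and Raman \cite{MR}&$\Theta(\lg N)$&$O(N^{1+\varepsilon})$\\
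Raman and Ramnath \cite{RR}&$\Theta(\lg^2N)$&$O(N\lg^2N)$\\
Frederickson \cite{Fre}&$\Theta(\lg^3N)$&$O(N\lg N/\lg\lg N)$\\
Elmasry et al.\ \cite{EJKS}&$S\ge\lg^3N$&$O(N\lg^*(N/S)+N\lg N/\lg S)$\\
\hline
This paper&$\Theta(\lg N)$&$O(N\lg k)$\\
This paper&$\Theta(\lg^{1+\varepsilon}N)$&$\Theta(N\ceils{\lg k/\lg\lg N})$\\
This paper&$S\ge\lg N$&$O(N\ceils{\lg k/\lg(2S/\lg k)})$\\
\hline
\end{tabular}
\end{center}
\end{table}

Table~\ref{tab} compares the resulting bounds with earlier ones. Our main result, Theorem~\ref{thm:main}, extends the trade-off of Elmasry et al.~\cite{EJKS} down to a constant number of words and replaces $\lg N$ by $\lg k$. For instance, $S$ bits suffice for linear time whenever $k\le S^{O(1)}$ and $k\le N/\lg^2N$. Section~\ref{sec:lower} shows that the trade-off is optimal outside two narrow ranges of the parameters, which we describe in Section~\ref{sec:concl}.

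\section{Previous results}

This section states the two results that we use as subroutines and reviews the other related work.

\subsection{Multi-pass selection}

The algorithm of Munro and Paterson~\cite{MP} reads its input sequentially and tightens a pair of filters in every pass. Its running time was analysed by Frederickson~\cite{Fre}; see also \cite[Section 2.1]{EJKS}.

\begin{theorem}[\cite{MP,Fre}]\label{thm:mp}
With $O(s)$ words, where $s=\Omega(\lg^2n)$, selection in a sequence of $n$ elements takes $O(\ceils{\lg n/\lg s})$ sequential passes and $O(n\lg s+n\lg n/\lg s)$ time.
\end{theorem}

Frederickson reduced the term $n\lg s$ to $n\lg^*s$. Elmasry et al.\ combined his algorithm with a stack of bit vectors that lets a scan skip eliminated elements. They obtained the following bound.

\begin{theorem}[\cite{EJKS}]\label{thm:ejks}
For $\lg^3N\le S\le N$, selection from a read-only array takes $O(N\lg^*(N/S)+N\lg N/\lg S)$ time with $O(S)$ bits.
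\end{theorem}

\subsection{Smaller workspace, small ranks, and integers}

Munro and Raman~\cite{MR} achieved $O(N^{1+\varepsilon})$ time with $O(1)$ words by recursing into a block that contains many active elements. Our descent through shrinking zones builds on this idea. Raman and Ramnath~\cite{RR} achieved $O(N\lg^2N)$ time with $O(\lg N)$ words, and $O(sN^{1+1/s}\lg N)$ time with $s\le\lg N$ words. For small ranks, extracting $s$ elements per scan gives $O(N\ceils{k/s})$ time; see \cite[Lemma 4.2]{BBBDM}.

For integers in $\{1,\ldots,U\}$ and $O(1)$ words, Chan, Munro, and Raman~\cite{CMR} gave algorithms with running times $O(N\lg U)$ and $O(N\lg N\lg\lg U)$. For $U\ge N$, our comparison-based bound is at least as good as both.

\subsection{Lower bounds}

Chan~\cite{Cha} proved that a deterministic comparison-based multi-pass streaming algorithm with $s$ cells needs $\Omega(N\lg^*(N/s)+N\lg N/\lg s)$ time to find the median. For randomized comparison-based algorithms with random access he proved the tight bound $\Theta(N\lg(\lg N/\lg S))$. Beame, Liew, and P\u{a}tra\c{s}cu~\cite{BLP} proved a lower bound of the latter form for oblivious algorithms on integers.

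\section{Basic toolbox}

We first fix an interface to the input, and then develop two operations on samples.

\subsection{Tables, zones, and samples}

Let $m=2^\mu\ge2$, where $\mu=O(\lg N)$. A \emph{table of order $m$} is a sequence of $m^2$ \emph{segments}. Each segment is a list of at most $m$ input elements, called \emph{candidates}, and no element occurs twice in the table. The table is not stored. Instead, every candidate has a \emph{handle} of $O(\mu)$ bits, and two procedures are available. Their cost is measured in \emph{steps}, a unit of time that depends on the table and is at least one.
\begin{description}
\item[\textit{compare}:] Compare two candidates, given their handles, in $O(1)$ steps.
\item[\textit{next}:] Return the handle of the first candidate of a given segment, or of the candidate following a given one in its segment, or report that there is none. Listing a whole segment in this way takes $O(m)$ steps.
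\end{description}
The procedures share $O(\lg N)$ bits of their own.

The array itself is a table. Take the least power of two $m$ with $m^3\ge N$, cut the array into segments of $m$ consecutive elements (the last ones may be short or empty), and use positions as handles. Then a step is constant time and $m^3<8N$. Other tables appear only in Section~\ref{sec:general}.

For $0\le d\le2\mu$, divide the table into $2^d$ blocks of $m^2/2^d$ consecutive segments. These are the \emph{zones of depth $d$}. Such a zone is named by $d$ bits, and it can be scanned in $O(m^3/2^d)$ steps with a cursor of $O(\mu)$ bits.

A candidate is \emph{active} if it is larger than the lower filter and at most the upper filter. Initially the filters are $-\infty$ and $+\infty$. Let $n$ be the number of active candidates, and let $n_Z$ be their number in a zone $Z$. If $n_Z>0$, let $F_Z(y)$ be the fraction of the active candidates of $Z$ that are at most $y$. For the whole table we write $F$.

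A \emph{sample of size $t$ and depth $d$} is a list $\cZ=(Z_1,\ldots,Z_t)$ of zones of depth $d$, each containing an active candidate. Repetitions are allowed. We put
\[
F_\cZ=\frac1t\sum_{i=1}^tF_{Z_i},
\]
and we write $\|\cdot\|$ for the supremum norm.

\subsection{Thinning a sample}

Given a sample $\cC=(C_1,\ldots,C_q)$, we want a sample of size $t$ with nearly the same distribution. Imagine a matrix with $q$ columns and $H=m^4$ rows. The entry in row $u$ and column $a$ is the $\ceils{un_{C_a}/H}$-th active candidate of $C_a$ in scanning order. Thus the $i$-th active candidate of $C_a$ fills the rows $u$ with
\begin{equation}\label{eq:rows}
\floors{(i-1)H/n_{C_a}}<u\le\floors{iH/n_{C_a}}.
\end{equation}
Row $u$ orders the columns by their entries, with ties broken by column number. Denote this total order by $\preceq_u$, and define
\[
P(a,b,c)=\bigl|\{u: a\preceq_uc\text{ and }b\preceq_uc\}\bigr|,
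\qquad
\Gamma(a,b)=\sum_{c=1}^qP(a,b,c).
\]
For $j=1,\ldots,t$, let $a_j$ be a column $a$ that minimizes
\begin{equation}\label{eq:score}
q\sum_{i<j}\Gamma(a_i,a)-(j-1)\sum_{b=1}^q\Gamma(b,a).
\end{equation}
The thinned sample is $\cC'=(C_{a_1},\ldots,C_{a_t})$. This rule is an instance of the standard greedy approximation of a mean in Hilbert space~\cite{Jon}, which also underlies kernel herding~\cite{CWS}.

\begin{lemma}\label{lem:thin}
$\|F_{\cC'}-F_\cC\|\le(3/t)^{1/3}+2/m$.
\end{lemma}

\begin{proof}
Define $v_a\in\{0,1\}^{Hq}$ by letting $v_a(u,c)=1$ if and only if $a\preceq_uc$. Then $\Gamma(a,b)=\langle v_a,v_b\rangle$. Let $\bar v$ be the mean of $v_1,\ldots,v_q$, and let $w_j=\sum_{i\le j}(v_{a_i}-\bar v)$. Expression~\eqref{eq:score} equals $q\langle w_{j-1},v_a\rangle$. A minimum is at most an average, so $\langle w_{j-1},v_{a_j}-\bar v\rangle\le0$. Hence $\langle w_j,w_j\rangle\le\langle w_{j-1},w_{j-1}\rangle+Hq$, and $\langle w_t,w_t\rangle\le tHq$.

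For $0\le\ell\le q$, let $g_u(\ell)$ be the fraction of $a_1,\ldots,a_t$ that are among the first $\ell$ columns under $\preceq_u$. If $c$ is the $\ell$-th column in this order, then coordinate $(u,c)$ of $w_t/t$ is $g_u(\ell)-\ell/q$. Therefore
\begin{equation}\label{eq:l2}
\frac1H\sum_{u=1}^H\ \frac1q\sum_{\ell=1}^q\bigl(g_u(\ell)-\ell/q\bigr)^2\le\frac1t.
\end{equation}
Let $\Delta_u=\max_\ell|g_u(\ell)-\ell/q|$. Start at a maximizing $\ell$ and move $j$ places, where $0\le j<q\Delta_u$. Move upwards if the deviation is positive and downwards if it is negative. Since $g_u$ is nondecreasing with values in $[0,1]$, we stay within $\{1,\ldots,q\}$, and the absolute deviation is still at least $\Delta_u-j/q$. The inner average in~\eqref{eq:l2} is thus at least $\int_0^{\Delta_u}z^2\,dz=\Delta_u^3/3$. By convexity, the mean of $\Delta_u$ over the rows is at most $(3/t)^{1/3}$.

Now fix $y$, and let $\tilde F_a$ be the fraction of the entries of column $a$ that are at most $y$. In every row $u$, the columns whose entry is at most $y$ form a prefix of $\preceq_u$. Averaging over the rows gives
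\[
\Bigl|\frac1t\sum_{j=1}^t\tilde F_{a_j}-\frac1q\sum_{a=1}^q\tilde F_a\Bigr|\le(3/t)^{1/3}.
\]
By~\eqref{eq:rows}, the number of rows filled by an active candidate of $C_a$ is within one of $H/n_{C_a}$. Hence $|\tilde F_a-F_{C_a}(y)|\le n_{C_a}/H\le1/m$, and the lemma follows.
\end{proof}

\subsection{Refining a sample}

A \emph{refinement} turns a sample $\cZ=(Z_1,\ldots,Z_t)$ of depth $d$ into a sample $\cZ'$ of size $t'$ and depth $d'$, where $d<d'\le2\mu$. It has an integer parameter $K$ satisfying
\begin{equation}\label{eq:K}
\max\{t,\ t',\ 2^{d'-d}\}\le K\le m.
\end{equation}
We define a sample $\cC$ of size $q=tK^2$ with one column for each pair $(i,j)$, where $1\le i\le t$ and $1\le j\le K^2$. That column is the zone of depth $d'$ containing the $\ceils{jn_{Z_i}/K^2}$-th active candidate of $Z_i$ in scanning order. We obtain $\cZ'$ by thinning $\cC$ to size $t'$.

The next lemma gives two implementations. The first saves space and the second saves scans.

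\begin{lemma}\label{lem:refine}
A refinement satisfies $\|F_{\cZ'}-F_\cZ\|\le5(t')^{-1/3}$. It can be performed
\begin{enumerate}
\item[(a)] in $O(K^{10}m^3/2^d)$ steps with $O(td+t'(d'+\lg K)+\mu)$ bits;
\item[(b)] if $d=0$ and $t=1$, in $O(m^3+K^6n)$ steps with $O(K^4\mu)$ bits.
\end{enumerate}
\end{lemma}

\begin{proof}
The zone $Z_i$ has at most $K$ subzones $C$ of depth $d'$. Summing over those with $n_C>0$, we have $F_{Z_i}=\sum_C(n_C/n_{Z_i})F_C$. The active candidates of $C$ are consecutive in scanning order, so the number of values $j$ that choose $C$ is within one of $K^2n_C/n_{Z_i}$. Hence $\|F_\cC-F_\cZ\|\le1/K$. By Lemma~\ref{lem:thin} and~\eqref{eq:K}, the total error is at most $(3/t')^{1/3}+3/t'\le5(t')^{-1/3}$.

(a) We store $\cZ$ and the column numbers chosen so far, and we recompute each value $P(a,b,c)$ whenever~\eqref{eq:score} needs it. To do so, we identify each of the three columns by two scans of its parent zone, and we count its active candidates. Then we move three cursors down the columns. From~\eqref{eq:rows} we compute the next row in which one of the three entries changes. The rows before it all have the same entries, so two comparisons and one addition account for them. Each cursor scans its zone once, and the whole evaluation takes $O(m^3/2^d)$ steps.

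There are at most $t'q(t'+q)q\le2K^{10}$ evaluations. We keep $O(1)$ counters, each of magnitude $m^{O(1)}$. At the end we translate the chosen column numbers into zone names.

(b) One scan counts the active candidates in each of the at most $K$ zones of depth $d'$. This determines the $q=K^2$ columns. We then sweep the matrix as in (a), but with one cursor for each of these zones that has an active candidate. The rows fall into at most $n$ runs during which no cursor moves. For each run we update all $q^2$ values of $\Gamma$ in $O(q^3)$ steps. Moving the cursors takes $O(m^3)$ steps in total. Once $\Gamma$ is stored, the greedy choices take $O(t'q^2)=O(K^5)$ steps.
\end{proof}

\section{Selection with $\Theta(\lg N)$ bits}\label{sec:const}

The algorithm works in \emph{rounds}, each of which tightens the filters. A round performs a chain of refinements whose errors add up, as in the deterministic construction of $\varepsilon$-approximations~\cite{Mat}. The early samples must be small because their zones are expensive to scan. The late samples must be small because their zones have long names. We let the sample size rise and then fall geometrically, which keeps the sum of the errors bounded.

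A round has an integer parameter $h$ with $h_0\le h\le\mu/22$, where $h_0\ge16$ is a constant fixed below. Put $\delta=2^{-\floors{h/4}}\le1/16$. Define
\[
d_1=22h,\qquad d_{j+1}=\min\{2\mu,\ d_j+\floors{d_j/11}\},\qquad
t_j=2^h\ceils{\min\Bigl\{\frac{d_j}{d_1},\frac{2\mu}{d_j}\Bigr\}},
\]
and let $J$ be the first index with $d_J=2\mu$. Note that $t_1=t_J=2^h$. Let $r$ be the rank of the answer among the $n$ active candidates. The round proceeds as follows.
\begin{enumerate}
\item Refine the sample consisting of the whole table into a sample $\cZ_1$ of size $t_1$ and depth $d_1$, with $K=2^{22h}$.
\item For $j=1,\ldots,J-1$, refine $\cZ_j$ into a sample $\cZ_{j+1}$ of size $t_{j+1}$ and depth $d_{j+1}$, and discard $\cZ_j$. Use Lemma~\ref{lem:refine}(a) with $K=2^{\floors{d_j/11}}$.
\item Now $\cZ_J=(Z_1,\ldots,Z_t)$ consists of $t=2^h$ segments. Call their active candidates \emph{splitters}. Evaluate
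\[
\hat F(y)=\frac1{t^2}\sum_{i=1}^t\floors{tF_{Z_i}(y)}
\]
at each splitter $y$ in turn. The new lower filter is the largest splitter with $\hat F(y)<r/n-\delta$. The new upper filter is the smallest splitter with $\hat F(y)\ge r/n+\delta$. A filter stays unchanged if there is no such splitter.
\item Update $n$ and $r$ with one scan of the table.
\end{enumerate}

\begin{lemma}\label{lem:round}
A round keeps the answer active and leaves at most $6\delta n+3$ active candidates. It can be performed
\begin{enumerate}
\item[(a)] in $O(2^{220h}m^3)$ steps with $O(2^h\mu)$ bits;
\item[(b)] in $O(m^3+2^{132h}n)$ steps with $O(2^{88h}\mu)$ bits.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition~\eqref{eq:K} holds in item~1 because $22h\le\mu$. In item~2 we have $2^{d_{j+1}-d_j}\le K\le m$. Writing $x=d_j/d_1\ge1$, we also have
\[
\max\{t_j,t_{j+1}\}\le2^h\ceils{12x/11}\le2^h\cdot3x\le2^h\cdot2^{hx-1}\le2^{2hx-1}\le K.
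\]

\emph{Resources.} The $j$-th refinement of item~2 takes $O(2^{-d_j/11}m^3)$ steps, and these costs sum to $O(m^3)$. Since $t_jd_j\le2^h(2\mu+d_j)\le2^{h+2}\mu$ for all $j$, and $\lg K\le d_{j+1}$, the space is $O(2^h\mu)$ bits. Item~3 evaluates $\hat F$ at most $tm$ times at $O(tm)$ steps each. This is $O(m^3)$ steps, because $t^2\le m$, and it needs $O(\mu)$ further bits. The bounds (a) and (b) follow by using the corresponding part of Lemma~\ref{lem:refine} in item~1.

\emph{Accuracy.} We have $d_{j+1}\ge\frac{23}{22}d_j$ for all $j<J-1$. The sums below are therefore bounded by geometric series:
\[
\|\hat F-F\|\le2^{-h}+\sum_{j=1}^J5t_j^{-1/3}
\le2^{-h}+5\cdot2^{-h/3}\sum_{j=1}^J\left(\Bigl(\frac{d_1}{d_j}\Bigr)^{1/3}+\Bigl(\frac{d_j}{2\mu}\Bigr)^{1/3}\right)=O(2^{-h/3}).
\]
We choose $h_0$ so that this is at most $\delta$ for all $h\ge h_0$. Then a new lower filter has $F<r/n$ and a new upper filter has $F\ge r/n$, so the answer remains active.

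\emph{Progress.} The value $\hat F(y)$ equals the value at the largest splitter not exceeding $y$, or $0$ if there is none. Let $y$ be a surviving candidate other than a new upper filter. Then $\hat F(y)<r/n+\delta$. If $\hat F(y)\ge r/n-\delta$, then $|F(y)-r/n|\le2\delta$, and there are at most $4\delta n+1$ such $y$. All other such $y$ have the same value of $\hat F$: its value at the new lower filter, or $0$ if that filter is unchanged. Their values of $F$ lie in an interval of length $2\delta$, so there are at most $2\delta n+1$ of them.
\end{proof}

Since $6\delta<1/2$, the new number $n'$ of active candidates satisfies
\begin{equation}\label{eq:shrink}
n'-6\le6\delta\,(n-6).
\end{equation}

\begin{theorem}\label{thm:const}
With $O(\lg N)$ bits, a candidate of any given rank in a table of order $m$ can be found in $O(m^3\mu)$ steps. In particular, selection from a read-only array takes $O(N\lg N)$ time with $O(1)$ words.
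\end{theorem}

\begin{proof}
If $\mu<22h_0$, the table has constant size. Otherwise we perform rounds with $h=h_0$ using Lemma~\ref{lem:round}(a). By~\eqref{eq:shrink}, at most six candidates are active after $O(\mu)$ rounds. We finish by scanning for successive minima.
\end{proof}

\section{Selection with $\Theta(S)$ bits}\label{sec:general}

More workspace allows a larger $h$, and hence fewer rounds. Lemma~\ref{lem:round}(b) keeps the cost of a round linear once the active candidates are sparse.

\begin{lemma}\label{lem:table}
Let $s\ge2$. With $O(s\mu+\lg N)$ bits, selection in a table of order $m$ takes $O(m^3(\lg s+\ceils{\mu/\lg s}))$ steps. If the table has at most $m^2$ candidates, it takes $O(m^3\ceils{\mu/\lg s})$ steps.
\end{lemma}

\begin{proof}
Let $h=\floors{\min\{\lg s,\mu\}/132}$. If $h<h_0$, then $s$ or $\mu$ is bounded by a constant, and Theorem~\ref{thm:const} suffices. Otherwise, perform rounds with parameter $h_0$ until $n\le m^3/2^{132h}$. This threshold is at least $m^2$. By~\eqref{eq:shrink}, $O(h)$ rounds reach it, and none is needed if there are at most $m^2$ candidates.

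Then perform rounds with parameter $h$ using Lemma~\ref{lem:round}(b). Each takes $O(m^3)$ steps and $O(s\mu)$ bits. Since $\lg(1/(6\delta))=\Omega(h)$, at most six candidates are active after $O(\mu/h)=O(\ceils{\mu/\lg s})$ rounds.
\end{proof}

For a small rank $k$, we apply this lemma to two tables of order $k^{O(1)}$. This reduces the number of rounds, and it also shortens the cursors and counters, so that more of them fit into the workspace. From now on, let
\[
s=\frac{2S}{\lg k}\ge2,\qquad p=\ceils{\frac{\lg k}{\lg s}},
\]
and let $\kappa$ be the least power of two that is at least $k$.

\begin{lemma}\label{lem:small}
If $\kappa^{15}\le N$, the $k$-th smallest element can be found in $O(Np)$ time with $O(S)$ bits.
\end{lemma}

\begin{proof}
Cut the array into $\kappa^{15}$ \emph{pieces} whose lengths differ by at most one. Group them into $\kappa^{10}$ \emph{buckets} of $\kappa^5$ consecutive pieces.

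The first table has order $m=\kappa^5$, and a step is $N/\kappa^{15}$ time. It has one segment per bucket, whose only candidate is the minimum of the bucket. The handle of this candidate is the number of the piece containing it. We recover the candidate by scanning that piece, in $O(1)$ steps, and we list a segment by scanning its bucket, in $O(m)$ steps. We select the $k$-th smallest candidate $\theta$ and store its position. The $k$ smallest input elements are all at most $\theta$, and exactly $k$ buckets contain an element that is at most $\theta$.

The second table has order $m=\kappa^3$, and a step is $N/\kappa^9$ time. Each of its $\kappa^6$ segments covers $\kappa^4$ consecutive buckets. The candidates are the elements that are at most $\theta$ and are among the $k$ smallest of their bucket. There are at most $k^2\le m$ of them in total. A handle consists of a bucket number and a rank within that bucket, and handles are listed lexicographically.

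Finding successive minima recovers a candidate with at most $k$ scans of its bucket, which is $O(1)$ steps. The procedure \textit{next} first tries the next rank in the same bucket. If that gives no candidate, it scans the following buckets of the segment for an element that is at most $\theta$. Listing a segment thus takes $O(N/\kappa^6)$ time plus $O(1)$ steps per candidate, which is $O(m)$ steps. The candidates include the $k$ smallest input elements, so the $k$-th smallest candidate is the answer.

In both tables there are at most $m^2$ candidates, $\mu=\Theta(\lg k)$, and $m^3$ steps amount to $N$ time. Lemma~\ref{lem:table} completes the proof.
\end{proof}

Combining these tools gives our main result.

\begin{theorem}\label{thm:main}
Let $\lg N\le S\le N$. With $O(S)$ bits of workspace, the $k$-th smallest of $N$ elements in a read-only array can be found deterministically in worst-case time
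\[
O\!\left(N\ceils{\frac{\lg k}{\lg(2S/\lg k)}}+N\lg^*\frac NS\right).
\]
The second term can be omitted if $k\le N/\lg^2N$ or $S\le N^{1/\lg^*N}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:small} we may assume that $\kappa^{15}>N$, so $\lg k=\Theta(\lg N)$. If $S\le\lg^4N$, apply Lemma~\ref{lem:table} to the array itself. Here $\lg s=O(\lg\lg N)$ and $p=\Omega(\lg N/\lg\lg N)$, so the time is $O(Np)$.

If $S>\lg^4N$, then $p=\Theta(\lg N/\lg S)$, and Theorem~\ref{thm:ejks} gives the displayed bound. Its first term dominates when $S\le N^{1/\lg^*N}$.

It remains to treat $S>\lg^4N$ and $k\le N/\lg^2N$. Form buckets of $\floors{\lg N}$ consecutive elements. Apply Theorem~\ref{thm:mp}, with $S/\lg N$ words, to the sequence of bucket minima, and let $\theta$ be the $k$-th smallest of them. Apply it again to find the $k$-th smallest of the elements that are at most $\theta$. These lie in $k$ buckets. Both sequences thus have length $O(N/\lg N)$, so the two applications take $O(N)$ time apart from generating their input. They make $O(p)$ passes, each generated by one scan of the array.
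\end{proof}

\section{A lower bound in the random-access model}\label{sec:lower}

To assess Theorem~\ref{thm:main}, we show that $\Omega(N\ceils{\lg k/\lg S})$ comparisons are necessary. The argument cuts a computation into windows and takes a union bound over memory states, following Borodin et al.~\cite{BFKLT} and Chan~\cite{Cha}. It steers the answer into a narrow range by adjusting elements outside that range, as in~\cite{MP,BLP}. An algorithm with random access might learn where the remaining candidates are by inspecting those adjustments. We make them too faint to be useful.

\subsection{Configurations}

We view an algorithm as a \emph{comparison branching program} with at most $2^S$ nodes, one for each memory state. Every non-terminal node compares two fixed positions and branches on the outcome. We may increase $S$ by a constant factor, so assume that $S\ge\lg N$ is a sufficiently large integer. Let $T$ be the worst-case number of comparisons. We may assume that $T\le NS$, since $\lg k\le S$. Put
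\[
\lambda=S^{-1},\qquad\rho=S^{-8},\qquad\beta=S^{-14},\qquad n_i=(2k-1)S^{-16i}.
\]
If $n_0<2S^{51}$, the trivial bound $T\ge N-1$ is enough. Otherwise, let $I$ be the largest integer with $n_I\ge2S^{51}$. Since $I\le S/(16\lg S)$, for any constant $C$ and large $S$ we have $(1\pm C/S)^{I+1}\in[1/2,2]$.

A \emph{configuration} consists of a set $A$ of \emph{live} positions and a total order on the other positions together with a symbol $*$. Giving the live positions distinct \emph{keys} in $[0,1]$ defines an input: they replace $*$ in the order of their keys. Keys are \emph{uniform} if they are drawn independently and uniformly.

A \emph{prober of length $t$} is a randomized adaptive procedure, with unlimited memory, that reads at most $t$ distinct positions. On reading a position, it learns whether it is live, its key if it is, and how it compares with the positions read before.

\begin{lemma}\label{lem:lower}
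There is a constant $C$ such that, for $0\le i\le I$, some distribution on configurations has the following properties.
\begin{enumerate}
\item[(P1)] With uniform keys, the number $X$ of live positions read by any prober of length $t$ satisfies $\E e^{\lambda X}\le e^{\lambda\gamma_it}$, where $\gamma_i=(1+C/S)^{i+1}n_i/N$.
\item[(P2)] With probability at least $\pi_i=\frac12(\beta/2)^i$, the configuration is \emph{good}. This means that $|A|\ge(1-C/S)^{i+1}n_i$, that the answer is live and has rank $r\in[|A|/3,2|A|/3]$ within $A$, and that the program makes at least $iN/32$ comparisons before it first compares two live positions.
\end{enumerate}
\end{lemma}

We prove the lemma by induction. For $i=0$, make each position live independently with probability $n_0/N$, and put the others above $*$ in index order. Then $\E e^{\lambda X}\le(1+(e^\lambda-1)n_0/N)^t$, which gives (P1). By Chebyshev's inequality, $|A|=(1\pm1/S)n_0$ with probability at least $1/2$. As $r=k$, this gives (P2).

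\subsection{The induction step}

Let $i<I$. Draw a configuration from the $i$-th distribution, draw uniform keys, and write $n=|A|$. A good configuration has $n\ge S^{51}$ and $\gamma_i\le4n/N$. Also, $\pi_i\ge\frac12S^{-16i}\ge1/N\ge2^{-S}$. The constants hidden in $O(\cdot)$ below do not depend on $C$.

\paragraph{Stopping the program.}
A live position is \emph{exposed} once it has been compared with another live position. Stop the program as soon as at least $n/2$ positions are exposed, or when it terminates. Let $R$ be the set of live positions that are still unexposed. The \emph{history} consists of the configuration, $R$, and the keys outside $R$. Changing keys in $R$ does not change the stopped run. Hence, given the history, the keys in $R$ are uniform.

In a good configuration, a complete run exposes every live position. Otherwise an unexposed position could be moved to either end of $A$, giving two different answers for the same run. So the stop occurs with at least $n/2$ exposed positions, and $|R|>n/2-2\ge n/3$.

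\paragraph{Finding a bin.}
Cut $[0,1]$ into \emph{bins} of length $\beta$. For a good configuration, call a bin \emph{near} if it is contained in $[r/n-\rho,r/n+\rho]$. There are at least $\rho/\beta=S^6$ near bins. A live position is \emph{spoiled} if the stopped run compares it with another live position whose key is in the same bin. We claim that, with probability at least $3\pi_i/4$, the configuration is good and the following hold.
\begin{enumerate}
\item[(i)] The stopped run makes at least $(i+1)N/32$ comparisons.
\item[(ii)] Some near bin contains at most $22\beta n/S$ spoiled positions.
\item[(iii)] In every interval whose ends are multiples of $\beta/2$, the number of keys is within $n^{2/3}$ of $n$ times its length.
\end{enumerate}

Following the program for $t$ comparisons from a fixed node is a prober of length $2t$. By (P1) and Markov's inequality, it reads more than $2\gamma_it+4S^2$ live positions with probability at most $e^{-4S}$. Over all nodes and all $t\le N$, the probability of such an event is at most $4^Se^{-4S}\le8^{-S}$. Outside this event, for a good configuration, any $t\le N$ consecutive comparisons involve at most $8tn/N+4S^2$ live positions. For $t\le N/32$ this is less than $n/2$, which proves (i).

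Cut the run into windows of $\floors{S^{11}N/(9n)}$ comparisons. By the same estimate, each window involves at most $S^{11}$ live positions. As $T\le NS$, there are at most $11nS^{-10}$ windows.

Fix a good configuration and a node. Reveal, one at a time, the keys of the first $S^{11}$ distinct live positions read from that node. The expected number of them in near bins is at most $2S^3$. By Chernoff's bound, this number exceeds $4S^3$ with probability at most $e^{-2S^3/3}$. Call a key a \emph{repeat} if it falls into a near bin that holds an earlier revealed key. While at most $4S^3$ near bins are occupied, the next key is a repeat with probability at most $4S^3\beta=4S^{-11}$. So $S$ or more repeats occur with probability at most $e^{-2S^3/3}+4^S/S!$. Summed over all nodes, this is at most $8^{-S}$.

Outside this event too, every window spoils at most $2S$ positions in near bins. The total is at most $22nS^{-9}$, and averaging over the near bins gives (ii). Hoeffding's inequality shows that (iii) fails for a good configuration with probability at most $8^{-S}$. Since $3\cdot8^{-S}\le\pi_i/4$, the claim follows.

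By averaging, there is a fixed bin $B$ such that, with probability at least $3\beta\pi_i/4$, the configuration is good and (i)--(iii) hold with $B$ as the bin in (ii). Note that $B\subseteq[1/4,3/4]$. Let $z$ be its midpoint.

\paragraph{The next configuration.}
If the configuration is good and $B$ is near, let $\sigma=8(r-zn)/|R|$. Otherwise let $\sigma=0$. Thus $\sigma$ is determined by the history, and $|\sigma|\le24\rho$. We make three changes.
\begin{enumerate}
\item If $\sigma>0$, decrease each key of $R$ in $[7/8,1]$ by $7/8$, independently with probability $\sigma$. If $\sigma<0$, increase each key of $R$ in $[0,1/8]$ by $7/8$, independently with probability $-\sigma$. We call the resulting keys of $A$ the \emph{adjusted} keys.
\item Mark every position independently with probability $\lambda^2$. The new live set $A'$ consists of the marked, unspoiled positions with keys in $B$.
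\item In the place of the old $*$, order $A\setminus A'$ by adjusted keys, and insert the new $*$ at $z$.
\end{enumerate}
Given the history, the adjusted keys of $R$ are independent. Their density $f$ equals $1+\sigma$ on $[0,1/8]$, $1-\sigma$ on $[7/8,1]$, and $1$ elsewhere.

\paragraph{Property (P2).}
Suppose that the stopped run compares two positions of $A$. Both are exposed, so their keys were not moved. If one of them is in $A'$, the key of the other is outside $B$. Hence every input of the new configuration produces the same stopped run, and that run never compares two positions of $A'$.

Suppose now that the old configuration is good and that (i)--(iii) hold with $B$. Given the history, the number of moved keys is binomial with mean $|r-zn|$. Given the configuration and the keys, the number of members of $A'$ in each half of $B$ is also binomial. By Hoeffding's inequality, we may assume that these three numbers are within $n^{2/3}$ of their means, at a loss in probability of at most $6e^{-2S^{17}}\le\beta\pi_i/4$.

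Since $n^{2/3}\le\lambda^2\beta n/S$, each half of $B$ then contains $(1\pm O(1/S))\lambda^2\beta n/2$ members of $A'$. Also, the number of adjusted keys below $z$ is within $2n^{2/3}$ of $r$. So the answer lies in $A'$, and its rank there is within $2n^{2/3}$ of the number of members of $A'$ in the lower half of $B$. As $\lambda^2\beta=S^{-16}$, the new configuration is good if $C$ is large enough. This happens with probability at least $\beta\pi_i/2=\pi_{i+1}$.

\paragraph{Property (P1).}
Take a prober of length $t$ for the new configuration with fresh uniform keys. We simulate it on the old configuration with the adjusted keys. The simulator draws the marks and the fresh keys itself. Whenever it reads a marked position with a key in $B$, it asks whether that position is spoiled. This determines everything that the prober sees.

Among the positions read, let $X$ count those in $A$, let $Y$ count those with a key in $B$, and let $G$ count those that have a key in $B$ and are marked. The prober reads at most $G$ members of $A'$. Write $\E'$ for expectation in this experiment.

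In a \emph{reference} experiment, with expectation $\E$, the keys are not adjusted and the questions are answered by fair coins. There the simulator is a prober of length $t$ for the $i$-th distribution, so (P1) applies to it. Fair coins reproduce the $G$ true answers with probability $2^{-G}$. Given the history, adjusting the keys changes the law of the keys read by the likelihood ratio $L=\prod f(y)$, where $y$ ranges over the keys read in $R$. Therefore
\begin{equation}\label{eq:change}
\E'e^{\lambda Y}\le\E\bigl[L\,2^Ge^{\lambda Y}\bigr].
\end{equation}

Consider the reference experiment. Given the history, each position read in $R$ multiplies $L^4$ by a factor with conditional mean $\int_0^1f^4\le1+2\sigma^2\le e^{4a_1}$, where $a_1=288\rho^2=288\beta\lambda^2$. Given only the configuration, each position read in $A$ multiplies $(2^Ge^{\lambda Y})^4$ by a factor with conditional mean $1-\beta+\beta e^{4\lambda}(1+15\lambda^2)\le e^{4a_2}$, where $a_2=\beta\lambda(1+O(\lambda))$. Multiplying along the reads gives
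\[
\E\bigl[(Le^{-a_1X})^4\bigr]\le1,\qquad\E\bigl[(2^Ge^{\lambda Y-a_2X})^4\bigr]\le1.
\]
Let $a=a_1+a_2=\beta\lambda(1+O(\lambda))\le\lambda/2$. Apply H\"older's inequality with exponents $4,4,2$ to~\eqref{eq:change}, and then Jensen's inequality and (P1):
\[
\E'e^{\lambda Y}\le\bigl(\E e^{2aX}\bigr)^{1/2}\le\bigl(\E e^{\lambda X}\bigr)^{a/\lambda}\le e^{a\gamma_it}.
\]

Return to the true experiment. Being spoiled does not depend on the marks. So each position read with a key in $B$ is marked with probability $\lambda^2$, independently of the past. Hence $\E'e^{2\lambda G-2bY}\le1$ for $b=\lambda^2(e^{2\lambda}-1)/2=\lambda^3(1+O(\lambda))$. The Cauchy--Schwarz and Jensen inequalities give
\[
\E'e^{\lambda G}\le\bigl(\E'e^{2bY}\bigr)^{1/2}\le\bigl(\E'e^{\lambda Y}\bigr)^{b/\lambda}\le\exp\bigl(\lambda\,(1+O(1/S))\,S^{-16}\gamma_it\bigr).
\]
For $C$ large enough, this is (P1) for $i+1$. Lemma~\ref{lem:lower} is proved. \qed

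\subsection{The resulting bounds}

\begin{theorem}\label{thm:lower}
For $S\ge\lg N$, every deterministic comparison-based algorithm that selects the $k$-th smallest of $N$ read-only elements with $O(S)$ bits makes $\Omega(N\ceils{\lg k/\lg S})$ comparisons in the worst case.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:lower}, a good configuration exists for $i=I$. Hence $T\ge\max\{N-1,IN/32\}$, where $I\ge\lg k/(16\lg S)-O(1)$.
\end{proof}

If $S\ge\lg^{1+\varepsilon}k$, then $\lg(2S/\lg k)=\Theta(\lg S)$. Theorems~\ref{thm:main} and~\ref{thm:lower} therefore give the following.

\begin{corollary}
Fix $\varepsilon>0$ and let $\max\{\lg N,\lg^{1+\varepsilon}k\}\le S\le N$. If $k\le N/\lg^2N$ or $S\le N^{1/\lg^*N}$, then deterministic comparison-based selection with $\Theta(S)$ bits has time complexity $\Theta(N\ceils{\lg k/\lg S})$.
\end{corollary}

\section{Conclusions}\label{sec:concl}

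The trade-off of Elmasry et al.\ extends to every workspace size and can be made sensitive to the rank. With a constant number of words, selection takes $O(N\lg k)$ time. If also $\lg k\le\lg^{1-\varepsilon}N$, its complexity is $\Theta(N\ceils{\lg k/\lg\lg N})$. We chose the constants for ease of proof, and they are far too large for practical use.

Our upper and lower bounds differ in two ranges. First, for $S=\lg^{1+o(1)}k$ they are up to a factor of $O(\lg\lg k)$ apart. For the median with $O(1)$ words, we have not decided between $N\lg N/\lg\lg N$ and $N\lg N$. The obstacle in our algorithm is that the first refinement of a faster round needs many counters at once. Wang's streaming lower bound for deterministic approximate counters~\cite{Wan} suggests that packing them into fewer words is difficult, but it does not cover random access. Second, when both $k>N/\lg^2N$ and $S>N^{1/\lg^*N}$, our upper bound retains the term $N\lg^*(N/S)$ of~\cite{EJKS}.

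\end{document}
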